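\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{problem}{Problem}
\newtheorem{example}{Example}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\xx}{\mathbf{x}}
\newcommand{\yy}{\mathbf{y}}
\newcommand{\zz}{\mathbf{z}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\vv}{\mathbf{v}}
\DeclareMathOperator{\sig}{sig}
\DeclareMathOperator{\Tr}{Tr}

\title{Sharp Degree Bounds for Nonlinear Craig Interpolant Generation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gan, Xia, Xue, Zhan and Dai showed that two mutually contradictory Archimedean
polynomial formulas $\phi(\xx,\yy)$ and $\psi(\xx,\zz)$ have an interpolant
$h(\xx)>0$, and that a semi-definite program (SDP) of some unspecified degree
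finds one. In this paper, we determine how that degree grows. Suppose the
formulas remain contradictory when every inequality is relaxed by $\delta$. We
first construct an interpolant of degree $O(\log(1/\delta))$. Then we prove
that the SDP is feasible at degree $O(\log^3(1/\delta))$, and at degree
$O(\log(1/\delta))$ if there are no local variables. All three orders are
optimal. The previous bound was polynomial in the inverse distance between the
two sets. Our constants are singly exponential in the number of variables, and
exponential dependence is necessary. To obtain them, we prove a singly
exponential degree bound for refuting systems of strict polynomial
inequalities. As an application, this gives a singly exponential degree bound
for Hilbert's 17th problem.
\end{abstract}

\section{Introduction}

A Craig interpolant explains why two formulas contradict each other using only
their common variables. This makes interpolants a basic tool in model checking
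\cite{McM} and invariant generation. For polynomial arithmetic, a main approach
is to search for an interpolant together with a sum of squares (SOS)
certificate. The search is an SDP, and its cost is governed by the degree of
the certificate.

In \cite{DXZ}, Dai et al. followed this approach for formulas with the same
variables, and concave quadratic formulas were treated in \cite{GDX}. In
\cite{Gan}, Gan et al. allowed local variables and arbitrary degrees. Their
main theorem says that, in the Archimedean case, a polynomial interpolant
exists and their SDP is feasible at a sufficiently high degree. It gives no
bound on this degree. Wu et al. \cite{Wu} extended the approach to unbounded
domains, under conditions at infinity.

Less is known about degrees. Acquistapace et al. \cite{AAB} showed that the
number and degrees of the defining polynomials do not bound the degree of a
separating polynomial. The closest work to ours is by Korda et al.
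\cite{Kor}. For two basic compact sets in $\RR^r$, without local variables,
they obtained the degree bound $O(\mathrm{dist}^{-6rT})$, where $T$ is a
{\L}ojasiewicz exponent. They first choose a separating polynomial and then
apply an effective version of Putinar's Positivstellensatz. The optimal version
is now known \cite{Blo,ZG}: a prescribed polynomial with positivity margin
$\varepsilon$ needs degree $\Theta(\varepsilon^{-1/2}\log^2(1/\varepsilon))$ in
the worst case. We show that the freedom to choose the interpolant brings an
exponential saving.

\begin{example}\label{ex}
For $0<\delta\le1/8$, let
\begin{align*}
\phi:\ &1-x^2-y_1^2-y_2^2-y_3^2\ge0\ \wedge\ y_1\ge0\ \wedge\ y_2\ge0\ \wedge\
\tfrac13(xy_3^2-y_1y_2-8\delta)\ge0,\\
\psi:\ &1-x^2\ge0\ \wedge\ -x\ge0.
\end{align*}
Here $x>0$ is an interpolant. Yet along a sequence $\delta\to0$, the least
degree at which the SDP of \cite{Gan} finds any interpolant is
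$\Theta(\log^3(1/\delta))$.
\end{example}

In this paper, we prove that this is the worst possible behaviour
(Theorems~\ref{main} and~\ref{lower}). The SDP is that of \cite{Gan},
unchanged, and no regularity of the constraints is assumed. The parameter
$\delta$ is of the kind used in $\delta$-decision procedures \cite{GZ}.

The logarithms come from Newman's rational approximation \cite{New}. Beigel et
al. \cite{BRS} used it to combine polynomial threshold functions. Zhao and Gan
\cite{ZG} used it to remove products of generators from a certificate, with
size $\exp(O(\log^2(1/\varepsilon)))$ for a fixed module. Our
Lemma~\ref{module} uses the same idea, with bounds uniform in the constraints.
The constants come from Theorem~\ref{psatz}, a singly exponential bound for
refutations. The best earlier bound we know for it that is independent of the
coefficients is the tower of five exponentials of Lombardi et al. \cite{LPR}.

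Section~\ref{s:pre} states the problem and the results. Section~\ref{s:ex}
constructs the interpolant, and Section~\ref{s:sos} its certificate.
Section~\ref{s:ref}, which is independent of these two, proves
Theorem~\ref{psatz}. Section~\ref{s:low} proves the lower bounds.
Sections~\ref{s:gen} and~\ref{s:app} treat disjunctions and applications, and
Section~\ref{s:con} lists what remains open.

\section{Preliminaries}\label{s:pre}

\subsection{Quadratic Module}

We write $|\xx|$ for the Euclidean norm and $\|p\|$ for the sum of the absolute
values of the coefficients of $p$, so that $\|pq\|\le\|p\|\|q\|$. The quadratic
module $\MM(f_1,\dots,f_m)$ consists of all $\sigma_0+\sum_i\sigma_if_i$ with
SOS polynomials $\sigma_i$. We write $\MM_D$ when every term has degree at most
$D$. The next two lemmas are standard.

\begin{lemma}\label{basic}
{\rm(i)} For $p\in\RR[x_1,\dots,x_r]$ of degree $e$,
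\[\|p\|\pm p\in\MM_{2e}(1-x_1^2,\dots,1-x_r^2)\subseteq\MM_{2e}(1-|\xx|^2).\]
{\rm(ii)} If $p\in\RR[t]$ has degree $e$ and is nonnegative on $[a,b]$, $a<b$,
then $p\in\MM_{e+2}(t-a,b-t)$.
\end{lemma}
\begin{proof}
For (i), use $2(1\pm\xx^\alpha)=(1\pm\xx^\alpha)^2+(1-\xx^{2\alpha})$ and
telescope the last term. Part (ii) follows from the Markov--Luk\'acs theorem
and $(b-a)(t-a)(b-t)=(t-a)^2(b-t)+(b-t)^2(t-a)$.
\end{proof}

\begin{lemma}[after Newman]\label{newman}
Let $p_{J,k}(t)=\prod_{j=0}^J(1+2^jt)^k$. Then
$|p_{J,k}(-t)|\le3^{-k}p_{J,k}(t)$ on $[2^{-J},1]$.
\end{lemma}
\begin{proof}
Each ratio $|1-2^jt|/(1+2^jt)$ is at most $1$. It is at most $1/3$ when
$2^jt\in[1,2]$.
\end{proof}

\subsection{Problem Description}

For contradictory $\phi(\xx,\yy)$ and $\psi(\xx,\zz)$, an \emph{interpolant} is
a formula $I(\xx)$ with $\phi\models I$ and $I\wedge\psi\models\bot$.

\begin{problem}\label{prob}
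Let $\phi=\bigwedge_{i=1}^mf_i(\xx,\yy)\ge0$ and
$\psi=\bigwedge_{j=1}^ng_j(\xx,\zz)\ge0$ be contradictory, where
$\xx\in\RR^r$. Assume that $f_1=1-|\xx|^2-|\yy|^2$, that
$g_1=1-|\xx|^2-|\zz|^2$, and that the other polynomials have norm at most $1$.
Find $D$ and $h\in\RR[\xx]$ such that
\begin{equation}\label{sdp}
h-1\in\MM_D(f_1,\dots,f_m),\qquad -h-1\in\MM_D(g_1,\dots,g_n).
\end{equation}
\end{problem}

This is the SDP of \cite{Gan}, and any solution gives the interpolant $h>0$.
Every Archimedean instance takes this form after scaling and adding the two
ball constraints. These lie in the original modules, so removing them again
adds at most the degree of their certificates to $D$.

We call $\delta\in(0,1/2]$ a \emph{gap} if the inequalities $f_i\ge-\delta$,
$g_j\ge-\delta$ have no common solution. A gap exists by compactness. Let
$d\ge2$ bound the degrees, let $\nu\ge2$ bound the total number of variables,
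and put
\[\kappa=(m+n)d,\qquad\lambda=\log_2(1/\delta).\]
When there is only one list of polynomials, $\kappa=md$. A quantity is
\emph{moderate} if it is at most $\kappa^{\nu^c}$ for an absolute constant $c$.
The letter $A$ denotes such a bound and may change from line to line. Note that
$A^{\nu^{O(1)}}$ is again moderate.

\begin{theorem}\label{main}
Consider an instance of Problem~\ref{prob} with gap $\delta$.
\begin{enumerate}
\item[(a)] There is an interpolant $h>0$ with $\deg h\le A\lambda$.
\item[(b)] The program \eqref{sdp} is feasible for some $D\le A\lambda^3$.
\item[(c)] If $\yy$ and $\zz$ are absent, it is feasible for some
$D\le A\lambda$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{lower}
In the three parts of Theorem~\ref{main}, degrees $\Omega(\lambda)$,
$\Omega(\lambda^3)$ and $\Omega(\lambda)$ are necessary, for sequences of
instances with $\nu\le4$, $m+n\le6$, $d\le3$ and $\delta\to0$. Moreover, there
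are quadratic instances with $m+n=O(\nu)$ and $\lambda=O(\nu)$ in which every
interpolant $h>0$ has degree $2^{\Omega(\nu)}$.
\end{theorem}

We shall twice use a grid of translations. Put $\rho=\delta/(8(\nu+1)3^d)$. If
$f$ is a constraint and $\vv$ has coordinates in $[0,\rho]$, then both the norm
of $f(\cdot+\vv)-f$ and its absolute value on $[-2,2]^\nu$ are at most
$\delta/8$. In at most $\nu$ variables, let $G_e$ be the grid with coordinates
in $\{0,\rho/e,\dots,\rho\}$, and let $\ell_\vv$, $\vv\in G_e$, be its tensor
Lagrange basis. Then
\begin{equation}\label{grid}
\sum_\vv\|\ell_\vv\|\le H_e:=(4e/\rho)^{\nu e},\qquad
\|q\|\le H_e\max_{G_e}|q|\quad\text{if }\deg q\le e.
\end{equation}

\section{Existence of an Interpolant of Logarithmic Degree}\label{s:ex}

We proceed in three steps. First, we find polynomials whose signs distinguish
the two projections with a margin. Second, we arrange their signs in a decision
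tree with moderately many leaves. Finally, we replace each test in the tree by
a rational function. We use the following known results.

\begin{theorem}[see \cite{BPR} for (i), (ii) and \cite{Mah} for (iii)]
\label{known}\leavevmode
\begin{enumerate}
\item[(i)] An existential formula in $O(\nu)$ variables, with at most $\kappa$
polynomials of degree at most $\kappa$, is equivalent to a quantifier-free
formula with $\kappa^{O(\nu^2)}$ polynomials of degree $\kappa^{O(\nu)}$.
Integer input of bit size $\tau$ gives integer output of bit size
$\tau\kappa^{O(\nu^2)}$.
\item[(ii)] Any $T$ polynomials of degree at most $e\ge1$ take $(2Te)^{O(r)}$
sign vectors on $\RR^r$.
\item[(iii)] For polynomials $q_i$ in $r$ variables whose degrees sum to $e$,
$\prod\|q_i\|\le2^{re}\|\prod q_i\|$.
\end{enumerate}
\end{theorem}

Let $P_1$ and $P_2$ be the projections on $\xx$ of
$\{f_i\ge-\delta/2\text{ for all }i\}$ and
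$\{g_j\ge-\delta/2\text{ for all }j\}$. Both lie in $B=[-2,2]^r$.

\begin{lemma}\label{tests}
There are moderately many $b_1,\dots,b_T\in\RR[\xx]$ of moderate degree and
norm at most $1/2$, and $\gamma\in[2^{-A\lambda},\delta/2]$, such that:
\begin{enumerate}
\item[(i)] for all $\xx\in P_1$ and $\xx'\in P_2$, some $b_i$ exceeds $2\gamma$
at one of these points and is below $-2\gamma$ at the other;
\item[(ii)] at each point of $B$, at most $r$ indices satisfy
$|b_i|\le2\gamma$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $S$ be the projection of $\{f_i\ge-\delta\text{ for all }i\}$. By
Theorem~\ref{known}(i), membership in $S$ is determined by the signs of a
nonempty family of nonconstant polynomials $a_j$ of norm $1$, with
$e=2\sum\deg a_j$ moderate. For $\vv\in G_e\subset\RR^r$, the set $P_1+\vv$
lies in $S$, and $P_2+\vv$ misses $S$.

Fix $\xx\in P_1$ and $\xx'\in P_2$, and consider
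$\prod_ja_j(\xx+\vv)a_j(\xx'+\vv)$ as a polynomial in $\vv$. Each factor has
norm between $3^{-\deg a_j}$ and $3^{\deg a_j}$. By Theorem~\ref{known}(iii)
and \eqref{grid}, the product has absolute value at least $2^{-re}3^{-e}/H_e$
at some $\vv\in G_e$. There every factor has absolute value at least
$2^{-re}9^{-e}/H_e$, and some $a_j$ has opposite signs at $\xx+\vv$ and
$\xx'+\vv$.

List the polynomials $2^{-e-2}a_j(\cdot+\vv)$, for all $j$ and $\vv\in G_e$, as
$\tilde b_1,\dots,\tilde b_T$. They have norm at most $1/4$, and they
distinguish $\xx$ from $\xx'$ with margin $\gamma_1=2^{-(r+1)e-2}9^{-e}/H_e$.
Put $b_i=\tilde b_i-c_i$, with $c_i$ independent and uniform in
$[0,\gamma_1/2]$, and put $\gamma=(\gamma_1/(36T4^e))^{r+1}$. Then (i) holds.

The $b_i$ are $4^e$-Lipschitz on $B$ in the maximum norm. Take a
$4^{-e}\gamma$-net of $B$ with at most $(3\cdot4^e/\gamma)^r$ points. If (ii)
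fails, then $r+1$ of the $|b_i|$ are at most $3\gamma$ at a point of the net.
This has probability at most
$T^{r+1}(3\cdot4^e/\gamma)^r(12\gamma/\gamma_1)^{r+1}<1$.
\end{proof}

For a word $\omega\in\{\pm1\}^j$, $0\le j\le T$, let
\[C_\omega=\{\xx\in B:\omega_ib_i(\xx)\ge-2\gamma\text{ for }i\le j\}.\]
Starting from the empty word, give $\omega$ two children whenever $j<T$ and
$C_\omega\ne\emptyset$. The signs of the polynomials $b_i\pm2\gamma$ at $\xx$
determine which $C_\omega$ contain $\xx$. By Lemma~\ref{tests}(ii), there are
at most $2^r$ such words of each length. Hence the number $N$ of leaves is
moderate, by Theorem~\ref{known}(ii).

By Lemma~\ref{tests}(i), the set $C_\omega$ of a leaf cannot meet both $P_1$
and $P_2$. Put $\epsilon_\omega=-1$ if it misses $P_1$, and $\epsilon_\omega=1$
otherwise. Let $J=\lceil\log_2(1/\gamma)\rceil$ and $p=p_{J,k}$, and define
\begin{gather*}
w(t)=\frac{p(t)^2}{p(t)^2+p(-t)^2},\qquad
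\pi_\omega=\prod_iw(\omega_ib_i),\\
Q_i=p(b_i)^2+p(-b_i)^2,\qquad Q=\prod_{i=1}^TQ_i,\qquad
h_k=2Q\sum_{\text{leaves }\omega}\epsilon_\omega\pi_\omega.
\end{gather*}
Then $h_k$ is a polynomial of degree at most $Ak\lambda$. Since
$w(t)+w(-t)=1$, the $\pi_\omega$ sum to $1$ over the leaves. Therefore
\begin{equation}\label{hk}
\pm h_k-1=Q\Big(1-4\sum_{\epsilon_\omega=\mp1}\pi_\omega\Big)+(Q-1).
\end{equation}
The univariate polynomial $p(t)^2+p(-t)^2-1$ is nonnegative on $\RR$, so $Q-1$
is SOS. By Lemma~\ref{newman}, $w\le9^{-k}$ on $[-1,-\gamma]$.

\begin{proof}[Proof of Theorem~\ref{main}(a)]
Take the least $k$ with $9^k\ge4N$. If $\phi(\xx,\yy)$ holds and
$\epsilon_\omega=-1$, then some $\omega_ib_i(\xx)$ lies in $[-1/2,-2\gamma)$.
Thus $\pi_\omega(\xx)\le9^{-k}$, and \eqref{hk} gives $h_k(\xx)\ge1$. In the
same way, $\psi$ implies $h_k\le-1$.
\end{proof}

\section{SOS Formulation}\label{s:sos}

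We now show that $h_k$ solves \eqref{sdp} for $k$ of order $\lambda^2$. The
main tool is the following theorem, whose proof is given in
Section~\ref{s:ref}. We write $a_I=\prod_{i\in I}a_i$.

\begin{theorem}\label{psatz}
Let $a_1,\dots,a_m\in\RR[x_1,\dots,x_\nu]$ have degree at most $d$, and suppose
that they are nowhere simultaneously positive. Then there is an identity
\begin{equation}\label{refut}
\sum_ls_l^2\,a_{I_l}=0
\end{equation}
with at least one term, where the $s_l$ are nonzero polynomials of degree at
most $(md)^{\nu^{O(1)}}$.
\end{theorem}

\begin{lemma}\label{module}
Let $f_1=1-|\xx|^2$, and let $f_2,\dots,f_m$ have norm at most $1$ and degree
at most $d$, in at most $\nu$ variables $\xx$. If the inequalities
$f_i\ge-\delta$ have no common solution, then
\[-1=\sigma_0+\sum_i\sigma_if_i\]
with SOS polynomials $\sigma_i$ of degree at most $A\lambda$, and
$\|\sigma_i\|\le2^{A\lambda^2}$ for $i\ge2$.
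\end{lemma}
\begin{proof}
A constant $f_i$ either gives the result at once or can be dropped, so assume
there is none. Theorem~\ref{psatz} applied to $t_i=(f_i+\delta)/2$ gives
$\sum_ls_l^2t_{I_l}=0$. Let $\mathcal G$ be the list consisting of $1$, the
$t_i-\delta/4$ and the $1-t_i$.

\emph{Step 1: removing products.} Take the least $J,k$ with
$2^{-J}\le\sqrt\delta/2$ and $3^k\ge20m$. Write
$p_{J,k}(\xi)=U(\xi^2)+\xi V(\xi^2)$. By Lemma~\ref{newman}, the function
$\theta(t)=4m(tV(t)^2/U(t)^2-1)$ satisfies $|\theta|\le1$ on $[\delta/4,1]$.
With $\theta_i=\theta(t_i)$, Lemma~\ref{basic}(ii) gives
$U(t_i)^4(1-\theta_i^2)\in\MM_{A\lambda}(\mathcal G)$. Now
\[t_I=\prod_{i\in I}\frac{U(t_i)^2}{V(t_i)^2}\ \prod_{i\in I}
\Big(1+\frac{\theta_i}{4m}\Big).\]
As a polynomial in the $\theta_i$, the last product differs from $1$ by less
than $1/2$ in norm. By Lemma~\ref{basic}(i), it lies in
$\frac12+\MM_{2m}(1-\theta_1^2,\dots,1-\theta_m^2)$. Put
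$Z=\prod_iV(t_i)U(t_i)^{2m+2}$. Then each $Z^2t_I$ is a nonzero square plus an
element of $\MM_{A\lambda}(\mathcal G)$. Multiplying $\sum s_l^2t_{I_l}=0$ by
$Z^2$ gives
\begin{equation}\label{homog}
\sum_{g\in\mathcal G}\tau_g\,g=0,
\end{equation}
where the $\tau_g$ are SOS, not all zero, of degree at most some
$e\le A\lambda$.

\emph{Step 2: producing the constant term.} Scale so that the maximum of
$\tau=\sum\tau_g$ on $G_e$ is $1$, attained at $\zeta$. Then
$\|\tau_g\|\le H_e$. Every $s$ of degree at most $e$ satisfies
$s(\zeta)=\sum_\vv\ell_\vv(\zeta-\xx)s(\xx+\vv)$. Put
$R=\sum_\vv\ell_\vv(\zeta-\xx)^2$. Lagrange's identity, applied to each square
in $\tau$, shows that
\[R\sum_\vv\tau(\xx+\vv)-1\quad\text{is SOS}.\]
Let $\vv\in G_e$. By the choice of $\rho$ and Lemma~\ref{basic}(i), the
polynomial $g(\xx+\vv)-\delta/8$ lies in $f_i/2+\MM_{2d}(f_1)$ if
$g=t_i-\delta/4$, and in $\MM_{2d}(f_1)$ for the other $g\in\mathcal G$. Sum
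the translates of \eqref{homog} over $G_e$ and multiply by $8R/\delta$. This
gives the required identity, with
$\sigma_i=(4R/\delta)\sum_\vv\tau_{t_i-\delta/4}(\xx+\vv)$ for $i\ge2$. The
norm of this polynomial is at most $H_e^{O(1)}\le2^{A\lambda^2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(b) and (c)]
For (c), apply Lemma~\ref{module} to all the constraints together, obtaining
$-1=\sigma_0+\sum\sigma_if_i+\sum\sigma_j'g_j$. As in \cite{Gan}, take
$h=1+2\sum\sigma_if_i$.

For (b), fix a leaf with $\epsilon_\omega=-1$. Since $C_\omega$ misses $P_1$,
Lemma~\ref{module} applies to the constraints of $\phi$ together with the
$\omega_ib_i+\gamma$, with $\gamma$ in place of $\delta$. Hence
\[-1-\sum_i\sigma_i(\omega_ib_i+\gamma)\in\MM_{A\lambda}(f_1,\dots,f_m),\qquad
\|\sigma_i\|\le M:=2^{A\lambda^2},\]
with SOS polynomials $\sigma_i(\xx,\yy)$ of degree at most $A\lambda$. Write
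$q\succeq q'$ if $Q(q-q')\in\MM_{Ak\lambda}(f_1,\dots,f_m)$, and put
$\pi_{\omega,i}=\pi_\omega/w(\omega_ib_i)$. Expanding $Q$ shows that
$Q\pi_\omega$, $(Q/Q_i)\pi_{\omega,i}$ and $Q(1-\pi_{\omega,i})$ are SOS.
Moreover $(t+\gamma)w(t)+9^{-k}\ge0$ on $[-1,1]$, so Lemma~\ref{basic} gives
\[Q_i\big((\omega_ib_i+\gamma)w(\omega_ib_i)+9^{-k}\big)
\in\MM_{Ak\lambda}(f_1).\]
Using these facts and $M-\sigma_i\in\MM_{A\lambda}(f_1)$, we obtain
\[-\pi_\omega\succeq\sum_i\sigma_i(\omega_ib_i+\gamma)\pi_\omega
\succeq-9^{-k}\sum_i\sigma_i\pi_{\omega,i}
\succeq-9^{-k}\sum_i\sigma_i\succeq-9^{-k}TM.\]
Choose $k\le A\lambda^2$ with $9^k\ge4NTM$. Then \eqref{hk} gives
$h_k-1\in\MM_{A\lambda^3}(f_1,\dots,f_m)$. The leaves with $\epsilon_\omega=1$
miss $P_2$, so the same argument treats $-h_k-1$.
\end{proof}

\section{Refutations of Singly Exponential Degree}\label{s:ref}

The proof of Theorem~\ref{psatz} has four steps. First, signatures attach an
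approximate signed measure to a system that has no refutation of low degree.
Second, Forster's sign-rank theorem shows that case distinctions are cheap.
Third, we eliminate one variable while multiplying degrees by a moderate
factor. Finally, a critical point argument keeps the formulas from growing when
this is repeated.

Several ingredients are classical. Transforming refutations along a proof, by
means of Hermite forms and generalized Taylor formulas, is the method of
\cite{LPR}. Lemma~\ref{measure}(ii) is a quantitative form of the fact that
isotropic Pfister forms are hyperbolic \cite{Lam}. Determining signs from few
products goes back to \cite{BKR}. For the critical point method and rational
univariate representations, see \cite{BPR}.

\subsection{Systems and Signatures}

Let $K$ be a field of real rational functions in $O(\nu)$ variables, enough of
which are kept unused (``fresh''). An element, tuple or matrix over $K$ has
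\emph{degree} at most $e$ if it can be written over one common denominator
using polynomials of degree at most $e$.

A \emph{system} is a list $\Sigma=(a_1,\dots,a_T)$ of nonzero elements of $K$,
read as the conditions $a_i>0$, with $T$ and all degrees moderate. Commas
denote concatenation. Every system below arises from the input by a bounded
number of constructions, so the exponent in $A$ remains absolute. A
\emph{refutation of degree $e$} is an identity \eqref{refut} with nonzero
polynomials $s_l$ of degree at most $e$. If there is none, $\Sigma$ is
\emph{$e$-consistent}. Deleting repeated entries raises the degree of a
refutation by at most $A$.

We also use systems over $K_q=K[\xi]/(q)$, where $q$ is irreducible of moderate
degree in $\xi$ and in the variables. There the entries and the $s_l$ may be
polynomial in $\xi$, and they must be nonzero in $K_q$.

Refutations can be \emph{specialized}. Suppose the entries are polynomial in
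some variables $t_i$. Substitute $p_i\pm\varepsilon_i$ or $-1/\varepsilon_i$
for $t_i$, where $p_i$ is $\xi$ or an element of moderate degree in the other
variables. Replace each polynomial by the coefficient of its lexicographically
lowest term in the $\varepsilon_i$. This map is multiplicative and sends
nonzero elements to nonzero elements. The terms of lowest order in
\eqref{refut} sum to zero. So a refutation of degree $e$ gives a refutation of
the image system of degree at most $Ae$. In particular, unused variables do not
affect consistency.

Fix $k\ge1$ and an $\RR$-linear map $L:K\to\RR$. Let $V_k$ be the space of
polynomials of degree at most $k$. For a symmetric $G\in K^{p\times p}$, define
\[\sig G=\frac{\text{signature of }v\mapsto L(v^{\mathsf T}Gv)
\text{ on }V_k^p}{\dim V_k}.\]
It is additive on direct sums, and $\sig(-G)=-\sig G$. We write
$\alpha\approx\beta$ if $|\alpha-\beta|\le A/k$, with $A$ independent of $L$
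and $k$.

\begin{lemma}\label{cong}
For every size $p$ and every invertible $M\in K^{p\times p}$ of degree at most
$e$,
\[|\sig(M^{\mathsf T}GM)-\sig G|\le Ape/k.\]
\end{lemma}
\begin{proof}
We may assume $e\le k$. Let $M$ be polynomial. It maps $V_{k-e}^p$ injectively
into $V_k^p$. So the two forms have isometric restrictions to subspaces of
codimension $p(\dim V_k-\dim V_{k-e})=O(p\nu e/k)\dim V_k$. Restriction changes
a signature by at most the codimension. If $M$ has denominator $c$, apply this
to both sides of $c^2M^{\mathsf T}GM=(cM)^{\mathsf T}G(cM)$.
\end{proof}

For a squarefree $b\in K[\xi]$, let $T_b(a)$ be the matrix of the form
$(w,w')\mapsto\Tr(aww')$ on $K[\xi]/(b)$ in the monomial basis. For systems
over $K$ and $K_q$ respectively, put
\[\mu(\Sigma)=2^{-T}\sum_I\sig(a_I),\qquad
\mu_q(\Sigma)=2^{-T}\sum_I\sig T_q(a_I).\]
Thus $\mu$ is the case $q=\xi$.

\begin{lemma}\label{measure}\leavevmode
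\begin{enumerate}
\item[(i)] $\mu_q(\Sigma)=\mu_q(\Sigma,a)+\mu_q(\Sigma,-a)$.
\item[(ii)] If $\Sigma$ has a refutation of degree $e$, then
$|\mu_q(\Sigma)|\le A(e+1)/k$.
\item[(iii)] If a system $\Sigma$ over $K$ is $k$-consistent, then
$\mu(\Sigma)=1$ for some $L$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) is immediate.

For (ii), let $\Omega=K_q[Z_1,\dots,Z_T]/(Z_i^2-a_i)$, with basis $(Z_I)$.
Pair two elements of $\Omega$ by taking the trace of the coefficient of
$Z_\emptyset$ in their product. This form is $\bigoplus_IT_q(a_I)$, and
multiplication by any element of $\Omega$ is self-adjoint. Number the terms of
the refutation $0,\dots,j$. Choose real symmetric pairwise anticommuting
matrices $\gamma_1,\dots,\gamma_j$ with $\gamma_l^2=1$, say of size $N$. Such
matrices exist as tensor products of the two real Pauli matrices. On
$\Omega\otimes\RR^N$, put
\[M_0=s_0Z_{I_0}\otimes1,\qquad M_1=\sum_{l\ge1}s_lZ_{I_l}\otimes\gamma_l.\]
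Both are self-adjoint, and
$M_1^2=\sum_{l\ge1}s_l^2a_{I_l}=-M_0^2$ is a nonzero element of $K_q$. So both
are invertible, and $M_1^{\mathsf T}GM_1=-M_0^{\mathsf T}GM_0$, where $G$
consists of $N$ copies of $\bigoplus_IT_q(a_I)$.

Over $K_q$, the entries of $M_0$ and $M_1$ are real linear combinations of the
$s_la_I$. By pseudo-division by $q$, both matrices have degree at most $A(e+1)$
over $K$. Their size over $K$ is $N2^T\deg_\xi q$. Lemma~\ref{cong} gives
$|\sig G|\le N2^TA(e+1)/k$. Since $\sig G=N2^T\mu_q(\Sigma)$, the large factor
$N2^T$ cancels.

For (iii), the convex hull of the compact set
$\{s^2a_I:s\in V_k,\ \|s\|=1,\ I\subseteq\{1,\dots,T\}\}$ misses $0$. Choose
$L$ positive on it. Then $\sig(a_I)=1$ for all $I$.
\end{proof}

\subsection{Case Distinctions}

A \emph{pattern} on a system $(a_1,\dots,a_T)$ is a list
$(\pm a_1,\dots,\pm a_j)$ with $j\le T$. It is \emph{full} if $j=T$, and
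\emph{live} if it is $0$-consistent.

\begin{theorem}[Forster \cite{For}]
If a real $N\times N'$ matrix has no zero entry and its sign matrix has
spectral norm $\beta$, then its rank is at least $\sqrt{NN'}/\beta$.
\end{theorem}

\begin{lemma}\label{few}
The number of live patterns on a system is moderate.
\end{lemma}
\begin{proof}
Suppose there are $N\ge1$ live patterns of length $j$. As in
Lemma~\ref{measure}(iii), each such $\sigma$ has a linear functional $L_\sigma$
that is positive on all subproducts of $\sigma$. Consider the $N\times2^j$
matrix $(L_\sigma(a_I))$. The rows of its sign matrix are distinct characters
of $(\mathbb Z/2)^j$, so $\beta=2^{j/2}$ and the rank is at least $\sqrt N$.
But the $a_I$ have moderate degree over a common denominator, so they span a
space of moderate dimension.
\end{proof}

Branching at each live pattern that is not full therefore gives a \emph{tree}
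with moderately many leaves. Each leaf is full or has a refutation of degree
$0$.

We say that $\Gamma$ \emph{extends} to a system with some property if, whenever
$\Gamma$ is $k$-consistent with $k\ge A$, some $\lfloor k/A\rfloor$-consistent
system containing $\Gamma$ has the property. We have three rules.

\smallskip\noindent\emph{Deciding.} For any given system, $\Gamma$ extends to
contain a full pattern on it. Indeed, choose $L$ with $\mu(\Gamma)=1$. Some
leaf $\sigma$ of the tree has $\mu(\Gamma,\sigma)\ge1/A$, and
Lemma~\ref{measure}(ii) applies.

\smallskip\noindent\emph{Calculating.} An $A$-consistent system cannot contain
$(a,-a)$, $(a,b,-a-b)$, $(a,b,-ab)$ or the negative of a square. Consider a
calculation with inequalities, valid in every ordered field containing $\RR$,
that involves moderately many elements of moderate degree. After we decide all
its nonzero elements at once, their signs obey every step. So $\Gamma$ extends
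to contain the conclusions. The sizes of real constants play no role.

\smallskip\noindent\emph{Naming.} Let $\Sigma(\mathbf t)$ be polynomial in
fresh variables $\mathbf t$. If $\Gamma$ contains $\Sigma(\mathbf p)$, with
$\mathbf p$ of moderate degree, then $\Gamma$ extends to
$(\Gamma,\Sigma(\mathbf t))$. This follows by specialization.

\subsection{Eliminating One Variable}

A \emph{predicate} is a system of polynomials together with a set of
\emph{accepted} full patterns on it. A system \emph{asserts} the predicate if
it contains an accepted pattern. It \emph{denies} the predicate if it contains
a full pattern that is not accepted.

\begin{lemma}\label{elim}
For each predicate $F(\uu,t)$ there is a predicate $\exists F(\uu)$ with the
following properties, where $t,t',t''$ are variables outside $\uu$.
\begin{enumerate}
\item[(a)] No $A$-consistent system asserts $F(\uu,t)$ and denies
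$\exists F(\uu)$.
\item[(b)] A system asserting $\exists F(\uu)$ extends to one asserting
$F(\uu,t)$, with $t$ fresh.
\item[(c)] A system that asserts $F(\uu,t')$, denies $F(\uu,t'')$ and contains
$b$ extends to one that asserts $F(\uu,t_0)$, denies $F(\uu,t_1)$ and contains
$b-(t_0-t_1)^2$, with $t_0,t_1$ fresh.
\end{enumerate}
\end{lemma}
\begin{proof}
Enlarge the system $\mathcal F$ of $F$ by all nonzero derivatives in $t$,
letting acceptance depend on the original entries only. This is harmless, by
deciding. Let $q$ range over the irreducible factors of positive $t$-degree of
members of $\mathcal F$, up to scalars and with $t$ renamed $\xi$. For nonzero
$a\in\RR[\uu,t]$, let $a^\pm\in K_q$ and $a^\infty\in K$ be its specializations
at $t=\xi\pm\varepsilon$ and at $t=-1/\varepsilon$. We apply this notation to
systems entrywise.

\emph{Step 1: a sign is recovered from its jumps.} We claim that, for every
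system $\Gamma$ and pattern $\sigma$ on $\mathcal F$,
\begin{equation}\label{jump}
\mu(\Gamma,\sigma(t))\approx\mu(\Gamma,\sigma^\infty)+\sum_q
\big[\mu_q(\Gamma,\sigma^+,t-\xi)-\mu_q(\Gamma,\sigma^-,t-\xi)\big].
\end{equation}
Both sides are averages over subproducts $g$ of $\Gamma$ and $a$ of $\sigma$.
If $q$ has even multiplicity in $a$ then $a^-=a^+$, and otherwise $a^-=-a^+$.
Square factors of $a$ can be removed by Lemma~\ref{cong}. So it suffices to
show, for $a$ squarefree of positive $t$-degree, that
\begin{equation}\label{jump1}
\sig(ga(t))\approx\sig(ga^\infty)+\sum_{q\mid a}
\big[\sig T_q(ga'(\xi))+\sig T_q(ga'(\xi)(t-\xi))\big].
\end{equation}

Let $f(\xi)=c\,\xi^p\beta(1/\xi)$ be squarefree of moderate degree, with
$\beta(0)=1$. Partial fractions give $1/f(z)=\sum_i\Tr(\xi^i/f')z^{-i-1}$.
Hence $T_f(1/f')=c^{-1}J\beta(S)^{-1}$, where $J$ is the anti-identity matrix
and $S$ is the upper shift. Since $JS=S^{\mathsf T}J$, this equals
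$c^{-1}M^{\mathsf T}JM$, where $M=\beta(S)^{-1/2}$ is given by a finite
binomial series. Multiplication by $f'$ is a congruence between $T_f(g/f')$ and
$T_f(gf')$. These congruences have moderate degree, and $J$ has signature $1$
or $0$ according as $p$ is odd or even. Thus $\sig T_f(gf')\approx\sig(gc)$ for
odd $p$, and $\sig T_f(gf')\approx0$ for even $p$.

Apply this to $f=(\xi-t)a(\xi)$ and to $f=a(\xi)$, and subtract. Split both
trace forms by the Chinese remainder theorem, which is again a congruence of
moderate degree. This gives \eqref{jump1}.

\emph{Step 2: counting left endpoints.} For a system $\Sigma$ in $\RR[\uu,t]$,
define
\[\chi(\Gamma;\Sigma)=\mu(\Gamma,\Sigma^\infty)+\sum_q\mu_q(\Gamma,\Sigma^+).\]
We claim that, for a full pattern $\sigma$,
\begin{equation}\label{thom}
\chi(\Gamma;\sigma)\approx\mu(\Gamma)\quad
\text{if $\Gamma$ contains $\sigma(t)$}.
\end{equation}
By Lemma~\ref{measure}, $\mu(\Gamma,\sigma(t))\approx\mu(\Gamma)$. Split each
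$\mu_q(\Gamma,\sigma^+)$ on the sign of $t-\xi$ and compare with \eqref{jump}.
It then suffices to refute, in moderate degree, the systems
\[(\sigma(t),\sigma^+,\xi-t)\quad\text{and}\quad(\sigma(t),\sigma^-,t-\xi).\]

Choose $f\in\mathcal F$ with $f(\xi)=0\ne f'(\xi)$. Let $\epsilon_i$ be the
sign that $\sigma$ gives to $f^{(i)}$. There is a formal identity
\begin{equation}\label{taylor}
\epsilon_1(f(z_1)-f(z_0))=\sum_{i\ge1}\sum_{j=0,1}
c_{ij}(z_1-z_0)^i\epsilon_if^{(i)}(z_j),\qquad c_{ij}\ge0.
\end{equation}
To see this, put $g(s)=f(z_0+s(z_1-z_0))$. Write $\epsilon_ig^{(i)}(s)$ as
$\epsilon_ig^{(i)}(0)+\int_0^s\epsilon_{i+1}g^{(i+1)}$ if
$\epsilon_i=\epsilon_{i+1}$, and as
$\epsilon_ig^{(i)}(1)+\int_s^1\epsilon_{i+1}g^{(i+1)}$ otherwise. Substitute
repeatedly in $\int_0^1\epsilon_1g'$.

The first system contains $\epsilon_0f'(\xi)$ and $\epsilon_1f'(\xi)$, so it is
refuted unless $\epsilon_0=\epsilon_1$. In that case take $(z_0,z_1)=(t,\xi)$.
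The second is refuted likewise unless $\epsilon_0=-\epsilon_1$, and then take
$(z_0,z_1)=(\xi,t)$. In both cases the left side of \eqref{taylor} is
$-\epsilon_0f(t)$, and each $\epsilon_if^{(i)}(z_j)$ is zero or an entry of the
system. This is a refutation, and \eqref{thom} follows.

\emph{Step 3: the count depends on moderately many signs.} We construct a
system $\mathcal G$ in $\RR[\uu]$ and real numbers $c(\sigma,\tau)$ such that
\begin{equation}\label{count}
\chi(\Gamma;\sigma)\approx c(\sigma,\tau)\mu(\Gamma)
\end{equation}
whenever $\sigma$ is a live full pattern on $\mathcal F$ and $\Gamma$ contains
the full pattern $\tau$ on $\mathcal G$.

Let $N$ be the number of such $\sigma$, and choose $j=\lceil2\log_2N\rceil$
random subproducts of $\mathcal F$. Two distinct full patterns give all of them
the same signs with probability $2^{-j}$. So some choice distinguishes all $N$
patterns. Let $\hat\sigma$ consist of the corresponding $j$ subproducts of
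$\sigma$.

The function $\chi(\Gamma;\cdot)$ is additive as in Lemma~\ref{measure}(i). By
specialization, it is $\approx0$ on systems with a refutation of degree $0$.
Splitting on the entries of $\hat\sigma$ one at a time gives
$\chi(\Gamma;\sigma)\approx\chi(\Gamma;\sigma,\hat\sigma)$. Splitting along the
tree of $\mathcal F$ gives
$\chi(\Gamma;\hat\sigma)\approx\chi(\Gamma;\sigma,\hat\sigma)$. In both
splittings, all other terms have refutations of degree $0$.

Now $\hat\sigma$ has only $2^j\le2N^2$ subproducts $a$. Each nonsingular matrix
$T_q(a^+)$ can be diagonalized over $\RR(\uu)$ by a congruence of moderate
degree: a real change of basis makes the leading principal minors nonzero, and
Cramer's rule then bounds the degrees in Gaussian elimination. Scale the
diagonal entries by squares to make them polynomials. Let $\mathcal G$ consist
of these entries and the $a^\infty$, for all $\sigma$, $a$ and $q$.

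The average of $\sig(gw)$ over the subproducts $g$ of $\Gamma$ is
$\mu(\Gamma,w)-\mu(\Gamma,-w)$. By Lemma~\ref{cong}, $\chi(\Gamma;\hat\sigma)$
is therefore, up to $\approx$, equal to $2^{-j}$ times a fixed sum of
moderately many such differences, with $w\in\mathcal G$. Each difference is
$\approx\pm\mu(\Gamma)$, with the sign that $\tau$ gives to $w$. This proves
\eqref{count}.

\emph{Step 4: parts (a) and (b).} Let $\exists F$ accept $\tau$ if
$c(\sigma,\tau)\ge1/2$ for some live $\sigma$ accepted by $F$. If
$\Gamma=(\tau,\sigma(t))$ is $k$-consistent, choose $L$ with $\mu(\Gamma)=1$.
Then \eqref{thom} and \eqref{count} give $c(\sigma,\tau)\approx1$, which proves
(a).

For (b), choose $L$ with $\mu(\Gamma)=1$, and an accepted live $\sigma$ with
$c(\sigma,\tau)\ge1/2$. Then $\chi(\Gamma;\sigma)\ge1/4$ for $k\ge A$. As $t$
is fresh, a refutation of $(\Gamma,\sigma(t))$ of degree $e$ specializes to
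every system in the definition of $\chi(\Gamma;\sigma)$. Hence
$1/4\le A(e+1)/k$.

\emph{Step 5: part (c).} Choose $L$ with $\mu(\Gamma)=1$. Let $\mathcal L_1$ be
the set of live accepted patterns, and $\mathcal L_0$ the set of all other
leaves of the tree of $\mathcal F$. Sum \eqref{jump} over
$\sigma\in\mathcal L_1$. The left side is $\approx1$ for $t=t'$ and $\approx0$
for $t=t''$. The terms at infinity do not depend on $t$. Split the remaining
terms along the tree, specialized on the other side of $\xi$. Pairs of patterns
from $\mathcal L_1$ cancel, leaving
\[\sum_q\sum_{\sigma\in\mathcal L_1,\ \omega\in\mathcal L_0}
\big[\mu_q(\Gamma,\sigma^+,\omega^-,t-\xi)
-\mu_q(\Gamma,\sigma^-,\omega^+,t-\xi)\big].\]
Suppose that for all these pairs the system
$(\Gamma,\sigma(t_0),\omega(t_1),b-(t_0-t_1)^2)$ has a refutation of degree
$e$. Specialize at $t_0=\xi\pm\varepsilon_0$ and $t_1=\xi\mp\varepsilon_1$. The
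last entry becomes $b$, which is in $\Gamma$. So the displayed sum has absolute
value at most $A(e+1)/k$ for both choices of $t$, and $1\le A(e+1)/k$. Hence
one of these systems is $\lfloor k/A\rfloor$-consistent. Its $\omega$ is live,
so it is full and not accepted.
\end{proof}

\subsection{Eliminating All Variables}

\begin{proof}[Proof of Theorem~\ref{psatz}]
We may assume that all $a_i$ are nonzero. For $0<\epsilon<1$ and $d'=md+3$, put
\[a_0=1-\epsilon|\xx|^2,\qquad P=a_0a_1\cdots a_m-2\epsilon-p,\qquad
p=\epsilon'\sum_ix_i^{d'}+\sum_i\epsilon_ix_i.\]
Here $\epsilon'>0$, the $\epsilon_i$ are generic, and all are so small that
$|p|<\epsilon$ follows from $a_0>0$ by bounding each monomial.

We shall refute $(a_0,\dots,a_m,P)$ in a moderate degree $e$ that does not
depend on $\epsilon$. This suffices. Having a refutation of degree $e$ means
that $0$ lies in the convex hull used in Lemma~\ref{measure}(iii), which is a
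closed condition on the coefficients. Letting $\epsilon\to0$ refutes
$(1,a_1,\dots,a_m,a_1\cdots a_m)$, and hence refutes $(a_1,\dots,a_m)$ in
degree $e+md$.

\emph{A curve through the critical points.} For $0\le j<\nu$, write
$\xx=(\uu,\yy)$ with $\uu=(x_1,\dots,x_j)$. In a graded order, the derivatives
$\partial P/\partial y_i$ have the coprime leading monomials $y_i^{d'-1}$, so
they form a Gr\"obner basis. The quotient by them is free over $\RR[\uu]$ of
rank $N=(d'-1)^{\nu-j}$, and division does not raise total degrees. By Sard's
theorem and the genericity of the $\epsilon_i$, they have $N$ distinct complex
zeros at $\uu=0$. Choose a real linear form $\ell(\yy)$ separating these zeros.
The determinant $\Delta(\uu)$ of $1,\ell,\dots,\ell^{N-1}$ in the monomial
basis is then nonzero. Cramer's rule gives polynomials $Y_i$ and $r_{il}$ with
\begin{equation}\label{rur}
\Delta(\uu)y_i-Y_i(\uu,\ell(\yy))=\sum_lr_{il}\,\partial P/\partial y_l,
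\end{equation}
and all these polynomials have moderate degree.

Let $W(\xx,v)=(a_0,\dots,a_m,P,P-v)$. Let $F_\nu$ be the predicate saying that
all entries of $W$ are positive. For $j<\nu$, let $E_j(\uu,v,t)$ say that all
entries of $\Delta^{2d'}W(\uu,Y(\uu,t)/\Delta,v)$ are positive; it accepts
nothing if one of them is the zero polynomial. Let $F_j(\uu,v)=\exists E_j$,
eliminating $t$. Each $F_j$ is defined directly from $P$, so its size is
moderate uniformly in $j$. We claim:
\begin{enumerate}
\item[(I$_j$)] no $C_j$-consistent system contains $W(\uu,\yy,v)$ and denies
$F_j(\uu,v)$, where $C_\nu=1$ and $C_{j-1}=AC_j$;
\item[(II$_j$)] a system asserting $F_j(\uu,v)$ extends to one containing
$W(\uu,\yy,v)$, with $\yy$ fresh.
\end{enumerate}
Both are trivial for $j=\nu$. For $j<\nu$, (II$_j$) follows from
Lemma~\ref{elim}(b), calculating and naming.

\emph{From {\rm(I$_j$)} to {\rm(I$_{j-1}$)}.} Now let
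$\uu=(x_1,\dots,x_{j-1})$, and let $\Delta,Y,\ell$ belong to the index $j-1$.
Put $F'(\uu,v)=\exists F_j$, eliminating $x_j$. By deciding $F_j$ and using
Lemma~\ref{elim}(a),(b), we get:
\begin{enumerate}
\item[(I$'$)] no $AC_j$-consistent system contains $W(\uu,\yy,v)$ and denies
$F'(\uu,v)$;
\item[(II$'$)] a system asserting $F'(\uu,v)$ extends to one containing
$W(\uu,\yy,v)$, with $\yy$ fresh.
\end{enumerate}
Suppose that $W(\uu,\yy^*,v^*)$, together with a pattern denying
$F_{j-1}(\uu,v^*)$, is $k$-consistent. We reach a contradiction by a bounded
number of extensions, provided $k\ge AC_j$ for a sufficiently large moderate
$A$. The idea is to move to a near-maximum of $P$, which must lie close to the
curve.

Below, $C,M,c_1,c_2$ are positive real constants depending only on the
polynomials fixed above. Each estimate is a calculation of moderate length. It
bounds the monomials of a fixed polynomial, or of its Taylor expansion, using
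$a_0>0$. In particular, $W$ yields $P<M$ and $a_0\cdots a_m>\epsilon$, and
hence $a_i>c_1$ for all $i$.

By naming, add $v'-M$ with $v'$ fresh. Decide $F'(\uu,v^*)$ and $F'(\uu,v')$.
The first is asserted, by (I$'$). The second is denied, since otherwise (II$'$)
would yield $P>v'>M$. Decide the sign of $v^*$ and put
\[P^*=P(\uu,\yy^*),\qquad\beta=P^*-\max(0,v^*)>0,\qquad\eta=c\beta\Delta^2,\]
where $c>0$ is a sufficiently small real constant. Apply Lemma~\ref{elim}(c) to
$F'$ with $b=\eta^4$, and then (II$'$). We obtain a system that contains
$W(\uu,\yy,v_0)$, denies $F'(\uu,v_1)$, and has $|v_0-v_1|<\eta^2$.

Let $\yy'$ be a tuple of moderate degree at which $a_0,\dots,a_m,P$ are
positive. Then $P(\uu,\yy')\le v_1$, since otherwise naming $\yy'$ would
contradict (I$'$). Thus
\begin{equation}\label{max}
P(\uu,\yy')<P(\uu,\yy)+\eta^2.
\end{equation}
We use this twice. Taking $\yy'=\yy^*$ gives $P(\uu,\yy)>P^*-\eta^2$. Next take
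$\yy'=\yy+c_2\nabla$, where $\nabla=\nabla_\yy P(\uu,\yy)$. For small $c_2$,
Taylor's formula shows that all $a_i(\uu,\yy')$ are positive and that
$P(\uu,\yy')\ge P(\uu,\yy)+c_2|\nabla|^2/2$. By \eqref{max}, each coordinate of
$\nabla$ has absolute value at most $C\eta$.

Put $\hat\yy=Y(\uu,\ell(\yy))/\Delta$. Multiplying \eqref{rur} by $\Delta$
gives $\Delta^2|y_i-\hat y_i|\le C\eta$, so $|y_i-\hat y_i|\le Cc\beta$. The
constants $C$ do not depend on $c$, and $\beta$ and $\Delta$ are bounded. For
small $c$ we therefore get $a_i(\uu,\hat\yy)>c_1/2$, $\eta^2\le\beta/2$, and
\[P(\uu,\hat\yy)>P(\uu,\yy)-\beta/2>P^*-\beta=\max(0,v^*).\]
Naming $t=\ell(\yy)$ gives a system that asserts $E_{j-1}(\uu,v^*,t)$ and still
denies $F_{j-1}(\uu,v^*)$. This contradicts Lemma~\ref{elim}(a), and proves
(I$_{j-1}$).

\emph{Conclusion.} The factor $A$ is the same for all $j$, so $C_0=A^\nu$ is
moderate. Suppose $(a_0,\dots,a_m,P)$ is $AC_0$-consistent. Add $P-v$ by naming
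$v=0$, and decide $F_0(v)$. It is asserted, by (I$_0$). By
Lemma~\ref{elim}(b), we can extend the system to contain the univariate
polynomials $a_i(Y(t)/\Delta)$, $1\le i\le m$, where $\Delta$ is now a real
number. Factor them into linear and positive definite quadratic factors.
Deciding the linear factors places $t$ in one of the open intervals cut out by
the real roots. Calculating then gives each polynomial the sign it has on that
interval. So $a_1,\dots,a_m$ are all positive at some real point, a
contradiction.
\end{proof}

\section{Optimality of the Bounds}\label{s:low}

We prove Theorem~\ref{lower} using rapidly growing moment sequences, a device
familiar from \cite{BCJ}. The first example in the proof is a continuous
analogue of the intersection of two majorities, for which Sherstov \cite{She}
proved a logarithmic lower bound. We use the estimate
\begin{equation}\label{theta}
\sum_{0\ne\alpha\in\mathbb Z^2}16^{-|\alpha|^2}\le(1+2/15)^2-1<1/2.
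\end{equation}

For an integer $l\ge1$, put $\varrho=2^{-32l}$, $\delta_l=\varrho^2/32$ and
$m_\alpha=\varrho^{\alpha_1+\alpha_2}16^{|\alpha|^2}$. Define a functional on
$\RR[y_1,y_2]$ by $\Lambda(\yy^\alpha)=(-1)^{\alpha_1\alpha_2}m_\alpha$ if
$\alpha_1+\alpha_2\le2l+2$, and $\Lambda(\yy^\alpha)=0$ otherwise.

\begin{lemma}\label{pseudo}
We have $\Lambda(gq^2)\ge0$ whenever $\deg q\le l$ and
\[g\in\{1,\ y_1,\ y_2,\ -y_1y_2-8\delta_l,\ \tfrac12-y_1^2-y_2^2\}.\]
\end{lemma}
\begin{proof}
For an exponent $e$ with $e_1+e_2\le2$, we have
$m_{\alpha+\beta+e}=16^{-|\alpha-\beta|^2}(m_{2\alpha+e}m_{2\beta+e})^{1/2}$.
By \eqref{theta}, $(-1)^{e_1e_2}\Lambda(\yy^eq^2)$ lies between $1/2$ and $3/2$
times $\sum_\alpha q_\alpha^2m_{2\alpha+e}$. It remains to note that, for
$\alpha_1+\alpha_2\le l$, the ratio $m_{2\alpha+e}/m_{2\alpha}$ is at least
$\varrho^2$ when $e=(1,1)$, and at most $2^{16-32l}$ when $e=(2,0)$ or $(0,2)$.
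\end{proof}

\begin{proof}[Proof of Theorem~\ref{lower}]
\emph{Part (a).} Let $0<a\le1/2$. Besides the ball constraints, take
$(x_i-a)/2\ge0$, $i=1,2$, in $\phi$. In $\psi$ take
$-(z_1^2x_1+z_2^2x_2)/2\ge0$ and $(z_1^2+z_2^2-1/4)/3\ge0$. Then $a/20$ is a
gap. An interpolant $h=\sum h_\alpha\xx^\alpha$ is positive on $[a,1/2]^2$ and
nonpositive on the three reflections of this square.

Choose $\beta$ maximizing $|h_\beta|a^{\beta_1+\beta_2}16^{|\beta|^2}$. At the
four points $(\pm a16^{2\beta_1},\pm a16^{2\beta_2})$ we have
$|h_\alpha\xx^\alpha|\le16^{-|\alpha-\beta|^2}|h_\beta\xx^\beta|$. By
\eqref{theta}, $h$ has the sign of $h_\beta\xx^\beta$ there, so the product of
its four values is positive. This is impossible if $a16^{2\deg h}\le1/2$. Hence
$\deg h=\Omega(\lambda)$.

\emph{Part (c).} Besides the ball constraints, take $x_1\ge0$ and $x_2\ge0$ in
$\phi$, and $(-x_1x_2-8\delta_l)/2\ge0$ in $\psi$. Then $\delta_l$ is a gap.
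Add the two identities in \eqref{sdp} and apply $\Lambda$. For $D\le2l$,
Lemma~\ref{pseudo} gives $-2\ge0$. So $D>2l$, while $\lambda=64l+5$.

\emph{Part (b).} Take Example~\ref{ex} with $\delta=\delta_l$ and $l$ large.
This is a gap: the other relaxed constraints give $xy_3^2-y_1y_2\le4\delta$,
whereas the cubic one requires at least $5\delta$. We show that \eqref{sdp} is
infeasible for $D=\lfloor l^3/10\rfloor$. Put $\gamma=2^{-l}$.

First, we find measures on the two sides of $x=0$ that are comparable up to
degree $D$. Let $\theta=(l-1)(\ln2)/D$ and
$x_i=\exp(-i\theta)/2\in[\gamma,1/2]$ for $0\le i\le D$. Put
$\omega(x)=\prod_i(x-x_i)$ and $w_i=1/|x_i\omega'(x_i)|$. Let $\mu_\pm$ have
mass $w_i^2$ at $\pm x_i$. Since $\int_0^\infty\ln\coth(s/2)\,ds=\pi^2/4$,
\[w_j|\omega(-x_j)|=2\prod_{i\ne j}\coth(|i-j|\theta/2)
\le2\exp(\pi^2/(2\theta)).\]
For $\deg q\le D$, Lagrange interpolation gives
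$w_j|q(-x_j)|\le2\exp(\pi^2/(2\theta))\sum_iw_i|q(x_i)|$. By Cauchy--Schwarz
and symmetry,
\begin{equation}\label{compare}
\mu_\mp(q^2)\le M\mu_\pm(q^2),\qquad
M=4(D+1)^2\exp(\pi^2/\theta)\le2^{3l^2}.
\end{equation}

Second, we show that $\Lambda$ is almost positive up to degree $D$. Extend it
to $\RR[y_1,y_2,y_3]$ by setting $y_3=0$. Let $U$ be the uniform probability
measure on the box $R=[\gamma^3,\gamma^2]^2\times[\gamma,1/2]$. For
$\deg q\le D$, expand $q$ at the corner $(\gamma^3,\gamma^3,\gamma)$ and bound
its derivatives by Markov's inequality. Together with the expansion in Legendre
polynomials, this gives
\[\|q(\gamma^3\yy)\|\le\exp(O(D^2\gamma))\max_R|q|
\le2(D+1)^3U(q^2)^{1/2}.\]
On a monomial of degree $j>l$, the functional $\Lambda$ has absolute value at
most $\gamma^{16j}\le\gamma^{13l}\gamma^{3j}$. Apply Lemma~\ref{pseudo} to the
part of $q$ of degree at most $l$, and bound the other terms in this way. For
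each $g$ of that lemma,
\begin{equation}\label{almost}
\Lambda(gq^2)\ge-3\gamma^{13l}\|q(\gamma^3\yy)\|^2\ge-2^{-12l^2}U(q^2).
\end{equation}

Finally, put $\mu'=2M\mu_--\mu_+$ and $L=\mu_+\otimes U+\mu'\otimes\Lambda$.
For $g'\in\{1,\frac12-x^2\}$ and $q\in\RR[x]$ of degree at most $D$,
\eqref{compare} gives $0\le\mu'(g'q^2)\le2M^2\mu_+(q^2)$. Let $f$ be $1$ or a
constraint of $\phi$. At $y_3=0$, it is a sum of at most two products
$g'(x)g(\yy)$, with coefficients in $[0,1]$. Also $f\ge\gamma^3/6$ on
$[\gamma,1/2]\times R$. Taking tensor products of these quadratic forms and
using \eqref{almost}, we get
\[L(fq^2)\ge\big(\gamma^3/6-4M^22^{-12l^2}\big)(\mu_+\otimes U)(q^2)\ge0\]
for all $q(x,\yy)$ of degree at most $D$. So a solution of \eqref{sdp} has
$L(h-1)\ge0$. But $L=2M\mu_-$ on $\RR[x]$, and $h\le-1$ on $[-1,0]$. This is a
contradiction.

\emph{Dependence on $\nu$.} Let $\yy,\zz\in\RR^s$ and $c=1/(s+1)$. Besides the
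ball constraints, let $\phi$ say that $y_i(y_i-c)=0$ for all $i$ and
$x=\sum_i2^{-i}y_i$. Let $\psi$ say that $z_i(z_i-c)=0$ for all $i$ and
$x=\sum_i2^{-i}z_i+2^{-s-1}c$. Write each equation $p=0$ as $\pm p/3\ge0$. The
projections are two interlacing sets of $2^s$ points, at distance $2^{-s-1}c$.
So $\deg h\ge2^s$. Relaxing by $\delta$ moves $x$ by at most $9\delta/c$, so
$2^{-s-6}c^2$ is a gap.
\end{proof}

\section{Generalizing to General Polynomial Formulas}\label{s:gen}

Gan et al. also allow $\phi$ and $\psi$ to be disjunctions of formulas as in
Problem~\ref{prob}. Their SDP then asks for a single $h$ that satisfies the
relevant condition of \eqref{sdp} for every disjunct. Let $m$ and $n$ count all
the inequalities, and let $\delta$ be a gap for every pair of disjuncts.

\begin{corollary}
Parts (a) and (b) of Theorem~\ref{main} hold for such formulas.
\end{corollary}
\begin{proof}
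Let $P_1$, $P_2$ and $S$ be the unions of the corresponding projections.
Section~\ref{s:ex} applies unchanged. In Section~\ref{s:sos}, apply
Lemma~\ref{module} to each pair of a leaf and a disjunct. The bound $M$ is
uniform, so one $h_k$ serves all disjuncts.
\end{proof}

\section{Applications}\label{s:app}

For rational input, the gap can be removed from the statement.

\begin{corollary}
If the coefficients in Problem~\ref{prob} are rational of bit size at most
$\tau$, then \eqref{sdp} is feasible for some $D\le A\tau^3$. For a fixed
number of variables, this SDP has size polynomial in $m$, $n$, $d$ and $\tau$.
\end{corollary}
\begin{proof}
The values of $\delta$ for which the relaxed constraints are solvable form a
half-line $[\delta^*,\infty)$ with $\delta^*>0$. By Theorem~\ref{known}(i),
$\delta^*$ is a root of a nonzero integer polynomial of bit size at most
$A\tau$. So there is a gap with $\lambda\le A\tau$. The SDP has $m+n+2$ blocks,
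each of size at most $(D+1)^\nu$.
\end{proof}

Theorem~\ref{psatz} needs neither boundedness nor a gap, so it applies to
Hilbert's 17th problem.

\begin{corollary}
If $p\in\RR[x_1,\dots,x_\nu]$ is nonnegative and has degree at most $d$, then
there is a nonzero SOS polynomial $\sigma$ of degree at most $d^{\nu^{O(1)}}$
such that $\sigma p$ is SOS.
\end{corollary}
\begin{proof}
Theorem~\ref{psatz} with $a_1=-p$ gives $\sigma_0-\sigma p=0$, with SOS
polynomials $\sigma_0$ and $\sigma$ that are not both zero. Hence $\sigma\ne0$.
\end{proof}

\section{Conclusion}\label{s:con}

For bounded formulas with gap $\delta$, the worst-case degree of a polynomial
interpolant has order $\log(1/\delta)$. The worst-case degree of the SDP of Gan
et al. has order $\log^3(1/\delta)$, or $\log(1/\delta)$ without local
variables. We have not determined the best power of $\nu$ in the constant
$\kappa^{\nu^{O(1)}}$; our lower bound leaves $\kappa^{O(\nu)}$ possible. The
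results concern exact feasibility, and the floating-point precision needed at
these degrees remains to be studied.

\end{document}
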